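# Sharp Slicing Bounds for Symmetric Bodies with Application to Marginal Densities

Claude

*Autonomous unpublished manuscript*

## Abstract

Volumes of sections are a basic tool in convex geometry, the geometry of numbers and probability. Ball's cube slicing theorem states that no hyperplane section of a cube exceeds $\sqrt2$ times a coordinate section. Sharp bounds of this kind have been extended to $\ell_p$-balls and product densities, but the proofs depend on a product structure that most bodies lack. We show that symmetry alone suffices. Among all convex bodies invariant under permutations and sign changes of the coordinates, and for every fixed subspace, the cube has the largest section relative to the coordinate section of the same dimension. In particular, Ball's constant $\sqrt2$ holds for every such body, and only cubes attain it. The comparison extends to affine subspaces, non-convex sets and vector-valued coordinates. For planar sections we also prove that the cross-polytope is the opposite extreme. As an application, we obtain the optimal bound on the marginal densities of exchangeable, coordinatewise unimodal random vectors, with no independence assumption.

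## 1 Introduction

Extremal sections of convex bodies have been studied for half a century (e.g., Hensley, 1979; Vaaler, 1979; Ball, 1986, 1989; Meyer and Pajor, 1988; see Nayar and Tkocz, 2023, for a survey), and the subject remains active (e.g., Ky, 2026; Tang and Tkocz, 2026). The usual benchmark is the coordinate section. For a body $K\subset\mathbb R^n$ and a $d$-dimensional subspace $E$, write

$$
\rho_K(E)=\frac{\operatorname{vol}_d(K\cap E)}{\operatorname{vol}_d(K\cap \mathbb R^d)},
$$

where $\mathbb R^d$ is spanned by the first $d$ coordinate vectors. For the cube $B_\infty^n=[-1,1]^n$, Vaaler (1979) proved that this ratio is at least $1$. Ball (1986) proved that it is at most $\sqrt2$ when $E$ is a hyperplane.

Most sharp results beyond the cube concern the $\ell_p$-balls $B_p^n$ and related $\ell_p$-sums (e.g., Barthe et al., 2005; Eskenazis, 2018). The closest to ours is the theorem of Meyer and Pajor (1988), extended to $p<1$ by Barthe (1995), that $\rho_{B_p^n}(E)$ is nondecreasing in $p$. Its proof writes the volume as an integral of the product $\prod_i e^{-|y_i|^p}$ and compares the factors one at a time, using the peakedness order of Kanter (1977).

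The natural class containing these examples consists of the *1-symmetric* convex bodies, meaning those invariant under permutations and sign changes of the coordinates. As an illustration, take the unit ball of the norm that sums the $k$ largest absolute coordinates. This norm is not a function of a sum of one-coordinate terms when $1<k<n$, so the product argument does not apply. The same difficulty arises for general Lorentz and Orlicz norms. Since 1-symmetric bodies have scalar covariance, the estimates of Hensley (1980) and Fradelizi (1999) give $\rho_K(E)\le\sqrt6$ for hyperplanes. Kalarickal et al. (2023) proved a Schur monotonicity property for suitably weighted hyperplane sections of these bodies. To our knowledge, the optimal upper bound on $\rho_K(E)$ over the class was not known, even for hyperplanes.

Here we determine this bound for every subspace. We prove that each 1-symmetric convex body satisfies

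$$
\rho_K(E)\le \rho_{B_\infty^n}(E).\tag{1}
$$

Taking $K$ to be the Euclidean ball gives Vaaler's theorem. In the other direction, (1) transfers every upper bound for sections of the cube to all 1-symmetric bodies, with no loss in the constant.

The proof extracts the coordinates of a random point of a cube section in decreasing order of size. Each extraction leaves a problem of the same form on an affine slice of a smaller cube. This descent through faces resembles that of Rogers (1958), and the faces of cube sections are also central to Ball and Prodromou (2009). Those arguments concern Euclidean distances and quadratic forms, whereas we control the joint law of the ordered coordinates.

Section 2 introduces the class of functions we consider and records the known results we use. Section 3 proves the comparison theorem, and Section 4 derives the sharp constants. Section 5 gives a matching lower bound for planes. Section 6 treats marginal densities, and Section 7 discusses the assumptions.

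## 2 A Symmetric Slicing Model

We allow each coordinate to be a vector. Fix $m\ge1$ and any norm $\|\cdot\|$ on $\mathbb R^m$. Write points of $(\mathbb R^m)^n$ as $y=(y_1,\dots,y_n)$, and let

$$
Q_n=\{y:\ \max_i\|y_i\|\le1\}.
$$

In the scalar case $m=1$ we use the absolute value, so that $Q_n=B_\infty^n$. Integrals over a $D$-dimensional affine subspace are taken with respect to its Euclidean volume $\operatorname{vol}_D$, which is counting measure when $D=0$.

Call $f:(\mathbb R^m)^n\to[0,\infty]$ *admissible* if

$$
f(y)=h(\|y_1\|,\dots,\|y_n\|),\tag{2}
$$

where $h$ is a Borel function that is (i) invariant under permutations of its arguments; and (ii) nonincreasing in each argument. In words, the coordinates are interchangeable, and enlarging one of them cannot increase $f$. The indicator of a 1-symmetric convex body is admissible, but no convexity is required in (2).

For a linear subspace $E$ of dimension $md$, with $1\le d\le n$, define

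$$
\kappa(E)=\frac{\operatorname{vol}_{md}(Q_n\cap E)}{\operatorname{vol}_{md}(Q_d)}.
$$

The comparison theorem needs only the Brunn–Minkowski inequality. To turn our comparisons into numerical bounds, we use four published results.

**(R1)** (Ball, 1986.) If $m=1$, $n\ge2$ and $a$ is a unit vector, then $\kappa(a^\perp)\le\sqrt2$. Equality holds exactly when $a=(\pm e_i\pm e_j)/\sqrt2$ with $i\ne j$.

**(R2)** (Ball, 1989.) If $m=1$, then $\kappa(E)\le\min\{2^{(n-d)/2},(n/d)^{d/2}\}$. The first bound is attained when $2d\ge n$, and the second when $d$ divides $n$.

**(R3)** (Oleszkiewicz and Pełczyński, 2000.) If $Q_n$ is the polydisc in $\mathbb C^n$, $n\ge2$, then the maximum of $\kappa(E)$ over complex hyperplanes $E$ is $2$.

**(R4)** Let $n\ge3$. The largest area of a two-dimensional central section of $B_\infty^n$ is $4\sqrt{\lceil n/2\rceil\lfloor n/2\rfloor}$ (Ivanov and Tsiutsiurupa, 2021). The smallest area of such a section of $B_1^n$ is $n^2\sin^3(\frac{\pi}{2n})/\cos(\frac{\pi}{2n})$ (Chasapis et al., 2022).

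## 3 Sections of Symmetric Bodies

We first state the comparison and the distributional inequality behind it. We then treat the largest coordinate, followed by the remaining ones, and end by passing to general admissible functions.

### 3.1 Formulation

**Theorem 1.** *Let $f$ be admissible and let $E$ be a subspace of dimension $md$, $1\le d\le n$. For every $z\in(\mathbb R^m)^n$,*

$$
\int_{E+z}f\ \le\ \kappa(E)\int_{(\mathbb R^m)^d}f(x_1,\dots,x_d,0,\dots,0)\,dx.\tag{3}
$$

*For each $E$, equality holds when $z=0$ and $f$ is the indicator of $Q_n$.*

Inequality (1) is the case $m=1$, $z=0$, $f=\mathbf 1_K$.

Let $\xi_1(y)\ge\dots\ge\xi_n(y)$ be the norms $\|y_i\|$ in decreasing order. Let $U^{(d)}$ be the vector $(\xi_1,\dots,\xi_d)$ evaluated at a uniform random point of $Q_d$.

**Theorem 2.** *Let $F\subset(\mathbb R^m)^n$ be an affine subspace of dimension $D\ge md$ with $\operatorname{vol}_D(F\cap Q_n)>0$, and let $Y$ be uniform on $F\cap Q_n$. For every bounded Borel function $\varphi$ on $[0,1]^d$ that is nondecreasing in each argument,*

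$$
\mathbb E\,\varphi\big(\xi_1(Y),\dots,\xi_d(Y)\big)\ \ge\ \mathbb E\,\varphi\big(U^{(d)}\big).\tag{4}
$$

For example, when $m=1$, the number of coordinates of $Y$ exceeding $t\in(0,1)$ in absolute value stochastically dominates a $\mathrm{Binomial}(d,1-t)$ variable.

### 3.2 The Largest Coordinate

We use the following standard consequence of the Brunn–Minkowski inequality (cf. Anderson, 1955).

**Lemma 1.** *Let $C=-C$ be a nonempty closed convex set, and let $E$ be a subspace of dimension $D\ge1$ with $C\cap E$ bounded. For every $z$:*

*(a) the function $v(s)=\operatorname{vol}_D(C\cap(E+sz))$ is even and nonincreasing on $[0,\infty)$;*

*(b) the function $r\mapsto r^{-D}\operatorname{vol}_D(rC\cap(E+z))$ is nondecreasing on $(0,\infty)$.*

*Proof.* Evenness follows from $C=-C$. Let $0\le s<s'$ and $A=C\cap(E+s'z)$. This set is compact and convex, and we may assume it is nonempty. With $\lambda=(1+s/s')/2$,

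$$
\lambda A+(1-\lambda)(-A)\subset C\cap(E+sz).
$$

The sets $A$ and $-A$ have equal volume and lie in translates of $E$. The Brunn–Minkowski inequality therefore gives $v(s)\ge v(s')$. The function in (b) equals $v(1/r)$. ∎

Let $Y$ be as in Theorem 2, with $d\ge1$. Applying part (b) to $C=Q_n$ yields

$$
\mathbb P\big(\xi_1(Y)\le r\big)=\frac{\operatorname{vol}_D(F\cap rQ_n)}{\operatorname{vol}_D(F\cap Q_n)}\le r^D\le r^{md},\qquad 0<r\le1.\tag{5}
$$

In particular, $\xi_1(Y)>0$ almost surely.

The first entry $R$ of $U^{(d)}$ has distribution function exactly $r^{md}$. Moreover, given the index and value of the largest block of a uniform point of $Q_d$, the other blocks are uniform on $RQ_{d-1}$. Hence

$$
U^{(d)}\ \overset{\text{law}}{=}\ \big(R,\ R\,U^{(d-1)}\big),\tag{6}
$$

where $R$ and $U^{(d-1)}$ are independent.

### 3.3 The Remaining Coordinates

We now show that conditioning on the largest block reproduces the original problem. Ties need some care, since they can have positive probability on $F$. Let $I(y)$ be the smallest index $i$ with $\|y_i\|=\xi_1(y)$, and write $I=I(Y)$.

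**Lemma 2.** *Let $Y$ be as in Theorem 2, with $d\ge2$. Let $Z\in(\mathbb R^m)^{n-1}$ be obtained from $Y$ by deleting $Y_I$ and dividing by $\|Y_I\|$. Almost surely, the conditional law of $Z$ given $(I,Y_I)$ is uniform on $F'\cap Q_{n-1}$, where $F'$ is an affine subspace of dimension at least $D-m$ and $F'\cap Q_{n-1}$ has positive volume in $F'$.*

*Proof.* Fix $i$ with $\mathbb P(I=i)>0$. The affine map $y\mapsto y_i$ on $F$ has some rank $s\le m$. Its nonempty fibers

$$
F_v=\{y\in F:\ y_i=v\}
$$

are parallel affine subspaces of dimension $D-s$. Up to a constant factor, Lebesgue measure on $F$ is the integral of the Lebesgue measures on these fibers over the image of the map. By Fubini's theorem, given $I=i$ and $Y_i=v$, the point $Y$ is uniform on

$$
A_v=\{y\in F_v:\ \|y_j\|<\|v\|\text{ for }j<i,\quad \|y_j\|\le\|v\|\text{ for }j>i\}.
$$

For almost every $v$ under the conditional law of $Y_i$ given $I=i$, we have $\operatorname{vol}_{D-s}(A_v)>0$ and $v\ne0$.

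Let $A'_v$ be defined in the same way, with all inequalities weak. Choose $y^0\in A_v$. By convexity of the norm, $(1-\varepsilon)y+\varepsilon y^0\in A_v$ for all $y\in A'_v$ and $0<\varepsilon\le1$. Thus $A'_v$ is the closure of the convex set $A_v$, and the two sets differ by a null set of $F_v$. The conditional law is therefore uniform on $A'_v$.

Deleting the $i$th block and dividing by $\|v\|$ is an injective affine map on $F_v$. If $F'$ denotes its image, the map carries $A'_v$ onto $F'\cap Q_{n-1}$. ∎

*Proof of Theorem 2.* We use induction on $d$, for all $n$ and $F$ simultaneously. The case $d=1$ follows from (5). For $d\ge2$, define

$$
\psi(r)=\mathbb E\,\varphi\big(r,\ rU^{(d-1)}\big),\qquad 0\le r\le1.
$$

This function is nondecreasing.

*Step 1:* With $Z$ as in Lemma 2, we have $\xi_{j+1}(Y)=\xi_1(Y)\,\xi_j(Z)$ for $1\le j\le d-1$.

*Step 2:* Condition on $(I,Y_I)$, which fixes $r=\xi_1(Y)$. Since $\dim F'\ge m(d-1)$, the induction hypothesis applies to $Z$ and the nondecreasing function $u\mapsto\varphi(r,ru)$. It gives

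$$
\mathbb E\big[\varphi(\xi_1(Y),\dots,\xi_d(Y))\mid I,Y_I\big]\ge\psi(\xi_1(Y)).
$$

*Step 3:* By (5), $\xi_1(Y)$ stochastically dominates $R$. Together with (6), this shows that

$$
\mathbb E\,\psi(\xi_1(Y))\ge\mathbb E\,\psi(R)=\mathbb E\,\varphi(U^{(d)}).
$$

Taking expectations in Step 2 proves (4). ∎

*Remark:* Even when $F$ is a linear subspace, $F'$ usually misses the origin. The induction therefore requires the statement for affine subspaces.

### 3.4 General Admissible Functions

*Proof of Theorem 1.* Replacing $h$ by $\min(h,M)$ and letting $M\to\infty$, we may assume that $h$ is bounded. Choose $t$ so large that $z/t$ is interior to $Q_n$. Put $F=E+z/t$, and let $Y$ be uniform on $F\cap Q_n$. By scaling,

$$
\int_{(E+z)\cap tQ_n}f=t^{md}\operatorname{vol}_{md}(F\cap Q_n)\ \mathbb E f(tY).\tag{7}
$$

Lemma 1(a) gives $\operatorname{vol}_{md}(F\cap Q_n)\le\operatorname{vol}_{md}(E\cap Q_n)$. By symmetry and monotonicity of $h$,

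$$
f(tY)\le h\big(t\xi_1(Y),\dots,t\xi_d(Y),0,\dots,0\big).
$$

Applying Theorem 2 to $\varphi(u)=-h(tu,0,\dots,0)$, we obtain

$$
\mathbb E f(tY)\le\mathbb E\,h(tU^{(d)},0,\dots,0)=\frac{1}{t^{md}\operatorname{vol}_{md}(Q_d)}\int_{tQ_d}f(x,0)\,dx.
$$

Substituting both bounds into (7) gives

$$
\int_{(E+z)\cap tQ_n}f\le\kappa(E)\int_{tQ_d}f(x,0)\,dx.
$$

Letting $t\to\infty$ proves (3). The equality statement is the definition of $\kappa(E)$. ∎

## 4 Sharp Constants

We first extend Ball's theorem and identify its equality cases.

**Corollary 1.** *Let $K\subset\mathbb R^n$, $n\ge2$, be a 1-symmetric convex body. For every unit vector $a$,*

$$
\operatorname{vol}_{n-1}(K\cap a^\perp)\le\sqrt2\ \operatorname{vol}_{n-1}(K\cap e_n^\perp).
$$

*Equality holds if and only if $K$ is a dilate of $B_\infty^n$ and $a=(\pm e_i\pm e_j)/\sqrt2$ with $i\ne j$.*

*Proof.* The inequality and the sufficiency of the stated conditions follow from (1) and (R1).

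Suppose equality holds. Then $\kappa(a^\perp)=\sqrt2$, so by (R1) and symmetry we may take $a=(e_1-e_2)/\sqrt2$. Consider the convex bodies

$$
K'=\{(t,w):(t,t,w)\in K\},\qquad K''=\{(t,w):(t,0,w)\in K\}
$$

in $\mathbb R\times\mathbb R^{n-2}$. We have $K'\subset K''$. The section by $a^\perp$ has volume $\sqrt2\operatorname{vol}(K')$, and the coordinate section has volume $\operatorname{vol}(K'')$. Equality therefore forces $K'=K''$.

Rescale $K$ so that $e_1$ lies on its boundary. Then $K\subset B_\infty^n$ by convexity and symmetry. If $K$ contains a zero-one vector with $k$ ones, $1\le k<n$, we can permute it into the form $(1,0,w)$. Since $K'=K''$, the body also contains $(1,1,w)$. Starting from $e_1$, we reach $(1,\dots,1)\in K$. Hence $K=B_\infty^n$. ∎

Combining Theorem 1 with (R2) and (R3) gives the next two results.

**Corollary 2.** *Let $K\subset\mathbb R^n$ be a 1-symmetric convex body. Every $d$-dimensional affine subspace $F$, $1\le d\le n$, satisfies*

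$$
\operatorname{vol}_d(K\cap F)\le\min\{2^{(n-d)/2},(n/d)^{d/2}\}\ \operatorname{vol}_d(K\cap\mathbb R^d).
$$

*The constant is optimal when $2d\ge n$ and when $d$ divides $n$.*

**Corollary 3.** *Let $\Omega\subset\mathbb C^n$, $n\ge2$, be a bounded permutation-invariant domain that is preserved when the coordinates are multiplied by arbitrary complex numbers of modulus at most one. For every complex affine hyperplane $F$,*

$$
\operatorname{vol}_{2n-2}(\Omega\cap F)\le2\operatorname{vol}_{2n-2}(\Omega\cap\mathbb C^{n-1}).
$$

*The constant $2$ is optimal.*

When the section is itself permutation invariant, the body need not be. Recall that a body is *unconditional* if it is invariant under sign changes of the coordinates.

**Corollary 4.** *Let $K\subset\mathbb R^n$, $n\ge2$, be an unconditional convex body, and let $H_t=\{y:\sum_i y_i=t\}$. Then*

$$
\operatorname{vol}_{n-1}(K\cap H_t)\le\frac{\kappa(H_0)}{n}\sum_{i=1}^n\operatorname{vol}_{n-1}(K\cap e_i^\perp),
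$$

*with equality for the cube and $t=0$.*

*Proof.* Let $f$ be the average of $\mathbf 1_{\pi K}$ over all coordinate permutations $\pi$. This function is admissible. Its integral over $H_t$ is the left-hand side, and its integral over $e_n^\perp$ is the average volume of the $n$ coordinate sections. Now apply Theorem 1. ∎

## 5 Planar Sections

For a line $E$, inequality (1) reduces to the first half of the familiar estimate $\|y\|_\infty\le N(y)\le\|y\|_1$, valid for symmetric norms with $N(e_1)=1$. We now extend the second half to planes. In this section and the next, $m=1$.

**Theorem 3.** *For every 1-symmetric convex body $K\subset\mathbb R^n$ and every two-dimensional subspace $E$,*

$$
\rho_{B_1^n}(E)\le\rho_K(E)\le\rho_{B_\infty^n}(E).\tag{8}
$$

*Consequently, for $n\ge3$,*

$$
\frac{n^2\sin^3(\frac{\pi}{2n})}{2\cos(\frac{\pi}{2n})}\ \le\ \rho_K(E)\ \le\ \sqrt{\lceil n/2\rceil\lfloor n/2\rfloor},
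$$

*and both bounds are attained.*

### 5.1 The Share of the Largest Coordinate

Let $Y$ have density proportional to $e^{-\|y\|_1}$ on the plane $E$. Define

$$
\Theta=Y/\|Y\|_1,\qquad T=\max\{1/2,\ \|\Theta\|_\infty\}.
$$

If $E$ is a coordinate plane, $T$ is uniform on $[1/2,1]$.

**Lemma 3.** *For every plane $E$ and $1/2\le t<1$, we have $\mathbb P(T>t)\le2(1-t)$.*

*Proof.* Call an index $i$ dominant if $|y_i|>\sum_{j\ne i}|y_j|$ for some $y\in E$. There are at most two dominant indices. Otherwise, three such vectors, restricted to the three indices, would form a strictly diagonally dominant matrix. That matrix is invertible, contradicting $\dim E=2$. It therefore suffices to prove, for each dominant $i$, that

$$
\mathbb P\big(|Y_i|>t\|Y\|_1\big)\le1-t.\tag{9}
$$

Choose a basis $u,w$ of $E$ with $u_i=1$ and $w_i=0$. For $y=su+\tau w$, put

$$
q(s,\tau)=\sum_{j\ne i}|y_j|,\qquad L(s,r)=\operatorname{vol}_1\{\tau:\ q(s,\tau)\le r\}.
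$$

Here $q$ is a seminorm with $q(0,1)>0$, and $\|y\|_1=|s|+q(s,\tau)$. By Lemma 1, $L(s,r)$ is even in $s$ and nonincreasing in $|s|$, while $L(s,r)/r$ is nondecreasing in $r$.

Fix $s$ and $b>0$, and set $c=L(s,b)/b$. Then $L(s,r)\le cr$ for $r\le b$, and $L(s,r)\ge cr$ for $r\ge b$. Hence

$$
\int_{\{q\le b\}}e^{-q}\,d\tau=\int_0^\infty e^{-r}L(s,\min(r,b))\,dr\le c(1-e^{-b}),
$$

$$
\int_{\{q>b\}}e^{-q}\,d\tau=\int_b^\infty e^{-r}\big(L(s,r)-L(s,b)\big)\,dr\ge ce^{-b}.
$$

If $c=0$, the first integral vanishes. In either case, it follows that

$$
\mathbb P\Big(\sum_{j\ne i}|Y_j|\le b\ \Big|\ Y_i=s\Big)\le1-e^{-b}.\tag{10}
$$

The density of $|Y_i|$ is proportional to $e^{-s}\int_0^\infty e^{-r}L(s,r)\,dr$. The integral is nonincreasing in $s\ge0$, so $|Y_i|$ is stochastically dominated by a standard exponential variable. With $\beta=(1-t)/t$, inequality (10) now gives

$$
\mathbb P\big(|Y_i|>t\|Y\|_1\big)\le\mathbb E\big(1-e^{-\beta|Y_i|}\big)\le\frac{\beta}{1+\beta}=1-t.
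$$

This proves (9). ∎

### 5.2 The Lower Bound

*Proof of Theorem 3.* The upper bound in (8) is (1). For the lower bound, let $N$ be the norm with unit ball $K$. Integration in polar coordinates with respect to $\|\cdot\|_1$ gives

$$
\frac{\operatorname{vol}_2(K\cap E)}{\operatorname{vol}_2(B_1^n\cap E)}=\mathbb E\,N(\Theta)^{-2}.\tag{11}
$$

The numbers $|\Theta_1|,\dots,|\Theta_n|$ sum to one, and none exceeds $T$. Their vector is therefore majorized by $(T,1-T,0,\dots,0)$, and so is a convex combination of permutations of the latter. Thus $N(\Theta)\le g(T)$, where

$$
g(t)=N(t,1-t,0,\dots,0).
$$

The function $g$ is convex and symmetric about $1/2$, so it is nondecreasing on $[1/2,1]$. By Lemma 3,

$$
\mathbb E\,N(\Theta)^{-2}\ge\mathbb E\,g(T)^{-2}\ge2\int_{1/2}^1g(t)^{-2}\,dt=\frac{\operatorname{vol}_2(K\cap\mathbb R^2)}{\operatorname{vol}_2(B_1^2)}.
$$

The last equality is (11) for the coordinate plane. Rearranging proves (8). The numerical bounds and their attainment follow from (R4). ∎

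## 6 An Application to Marginal Densities

Upper bounds on sections control the concentration of linear combinations. If $X_1,\dots,X_n$ are independent with densities bounded by $M$, the theorems of Rogozin (1987) and Ball (1986) bound the density of $\sum_i a_iX_i$ by $\sqrt2M$ for every unit vector $a$. Rudelson and Vershynin (2015) and Livshyts et al. (2016) treated several linear combinations at once, again under independence. Theorem 1 allows independence to be replaced by exchangeability and coordinatewise unimodality.

For a random vector $V$, let $M(V)$ denote the essential supremum of its density.

**Theorem 4.** *Let $X$ be a random vector in $\mathbb R^n$ with an admissible density. Let $W$ be an $n\times\ell$ matrix with orthonormal columns, $1\le\ell<n$. Then*

$$
M(W^\top X)\le\kappa(\ker W^\top)\,M(X_1,\dots,X_\ell)\le2^{\ell/2}M(X_1,\dots,X_\ell).
$$

*For every $W$, the first inequality is an equality when $X$ is uniform on $B_\infty^n$.*

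*Proof.* We first choose a suitable version of the density $f$. Let $\mathbf 1=(1,\dots,1)$, and replace $h(u)$ in (2) by $\lim_{\varepsilon\downarrow0}h(u+\varepsilon\mathbf 1)$. This changes $h$ at only countably many points of each line parallel to $\mathbf 1$, so the law of $X$ is unaffected. The new version is admissible and is unchanged by repeating the operation.

Put $d=n-\ell$. For $u\in[0,\infty)^d$, monotonicity gives

$$
h(u+\varepsilon\mathbf 1,\varepsilon\mathbf 1)\le h(u,\varepsilon\mathbf 1)\le h(u,0),
$$

so $h(u,\varepsilon\mathbf 1)\uparrow h(u,0)$ as $\varepsilon\downarrow0$. By monotone convergence, the marginal density $p(w)=\int_{\mathbb R^d}f(x,w)\,dx$ satisfies $p(\varepsilon\mathbf 1)\uparrow p(0)$. We also have $p\le p(0)$ everywhere and $p\ge p(\varepsilon\mathbf 1)$ on $[-\varepsilon,\varepsilon]^\ell$. By exchangeability, it follows that

$$
\int_{\mathbb R^d}f(x,0)\,dx=M(X_1,\dots,X_\ell).
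$$

With $E=\ker W^\top$, a density of $W^\top X$ is $w\mapsto\int_{E+Ww}f$. Theorem 1 and (R2) give the two inequalities.

For the uniform law on the cube, this density is continuous at the origin, where it equals $2^{-\ell}\kappa(E)$. Since $M(X_1,\dots,X_\ell)=2^{-\ell}$, the first inequality is then an equality. ∎

In particular, for every unit vector $a$, every $t\in\mathbb R$ and every $\varepsilon>0$,

$$
\mathbb P\big(|a^\top X-t|\le\varepsilon\big)\le2\sqrt2\,\varepsilon\,M(X_1).
$$

This covers uniform laws on Lorentz and Orlicz balls. It also covers sorted-$\ell_1$ densities proportional to $\exp\{-\sum_j\lambda_j\xi_j(x)\}$, with nonnegative weights not all zero. Interacting densities proportional to $\exp\{-\sum_iV(|x_i|)-\sum_{i<j}J(|x_i|,|x_j|)\}$ are covered whenever $V$ is nondecreasing and $J$ is symmetric and nondecreasing in each argument. There is no restriction on the strength of the interaction.

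## 7 Discussion

We have shown that the cube has the largest normalized sections among all 1-symmetric convex bodies, one subspace at a time. The maximal section problem for the whole class thus reduces exactly to the problem for the cube.

Both assumptions in (2) are needed. To see the role of monotonicity, let $X=(\epsilon_1V,\epsilon_2V)+\delta G$. Here $V$ is uniform on $[0,1]$, the $\epsilon_i$ are random signs and $G$ is standard Gaussian in $\mathbb R^2$, all independent. The law of $X$ is invariant under permutations and sign changes, and $M(X_1)\le1/2$. However, $M(X_1+X_2)\to\infty$ as $\delta\to0$.

Permutation invariance cannot be weakened to equality of the coordinate sections. Consider the unconditional cylinder

$$
K=\{y\in\mathbb R^3:\ y_1^2+y_3^2\le1,\ |y_2|\le\pi/4\},
$$

whose three coordinate sections all have area $\pi$, and let $E=(6,11,6)^\perp$. Since $6\sqrt2/11<\pi/4$, the section $K\cap E$ projects onto the whole unit disc in the $(y_1,y_3)$-plane. Hence $\rho_K(E)=\sqrt{193}/11$. Since $12/11>1$, the corresponding projection for the cube misses two corners of the square. Thus $\kappa(E)<\sqrt{193}/11$, and (1) fails for this body.

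Two questions are not resolved here. First, the cylinder does not violate the numerical bound $\sqrt2$. We do not know whether every hyperplane section of an unconditional convex body is at most $\sqrt2$ times its largest coordinate section. Second, we have the lower bound $\rho_K(E)\ge\rho_{B_1^n}(E)$ for lines and planes, but not for $3\le d\le n-1$. Extending it would make the cross-polytope and the cube the two extremes in every dimension.
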